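\documentclass[a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label=(\roman*)}

\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\fru}{\mathfrak{u}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\oO}{\operatorname{O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
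\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\CE}{\operatorname{CE}}
\newcommand{\BDiff}{\operatorname{BDiff}}
\newcommand{\BhAut}{\operatorname{BhAut}}
\newcommand{\BBlock}{\operatorname{B\widetilde{Diff}}}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{nthm}{Theorem}
\theoremstyle{remark}
\newtheorem*{nrem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Unstable homology of arithmetic groups and automorphisms of manifolds]{Unstable rational homology of arithmetic groups\\ and of automorphisms of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a rational homology class of $\GL_g(\bfZ)$, $\Sp_{2g}(\bfZ)$, or $\oO_{g,g}(\bfZ)$, of any degree, that vanishes stably already vanishes after one stabilisation. More generally, after restriction from rank $g+1$ to rank $g$, Borel's description of the cohomology of arithmetic groups with algebraic coefficients holds in all degrees and at all levels. In particular, a rational cohomology class on $\mathcal A_g$ is tautological if and only if it extends to $\mathcal A_{g+1}$. We deduce that unstable classes of homotopy automorphisms and block diffeomorphisms of $D^{2n}\sharp(S^n\times S^n)^{\sharp g}$ die after one stabilisation in degrees up to about $ng/3$.
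\end{abstract}

\maketitle

Let $W_{g,1}=D^{2n}\sharp(S^n\times S^n)^{\sharp g}$ with $2n\ge6$. Increasing $g$ induces stabilisation maps on the classifying spaces
\[\BDiff_\partial(W_{g,1}),\qquad \BBlock_\partial(W_{g,1}),\qquad \BhAut_\partial(W_{g,1})\]
of diffeomorphisms, block diffeomorphisms, and homotopy automorphisms. These maps are rational homology isomorphisms in a range of degrees linear in $g$ \cite{BM,GRW,Krannich,Sierra}. They cover inclusions of arithmetic subgroups of $\Sp_{2g}(\bfQ)$ if $n$ is odd and of $\oO_{g,g}(\bfQ)$ if $n$ is even. Put $c=1$ in the symplectic case and $c=0$ in the orthogonal case. Krannich \cite{Krannich} obtained the range $*\le g-2+c$ for the last two spaces from the following result \cite{BorelI,BorelII,Tshishiku}.

\begin{nthm}[Borel, Tshishiku]
Let $g\ge4-c$, let $\Gamma$ be a Zariski dense arithmetic subgroup of $\Sp_{2g}(\bfQ)$ or $\oO_{g,g}(\bfQ)$, and let $V$ be a finite-dimensional $\bfQ[\Gamma]$-module. In degrees $*\le g-2+c$, the cohomology $\oH^*(\Gamma;V)$ is the tensor product of the stable rational cohomology with $V^\Gamma$.
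\end{nthm}

Later versions of this theorem \cite{LiSun,BaderSauer} also concern a linear range, whereas the cohomological dimension of these groups is quadratic in $g$. Outside the stable range there is a great deal of further cohomology, and it is hard to compute. For instance, $\oH^*(\Sp_{2g}(\bfZ);\bfQ)$ was determined for $g=4,5$ only recently \cite{JiPayne}. The purpose of this paper is to show that the image of the stabilisation map can nevertheless be determined completely: no unstable class, in any degree, survives a single step.

Let $k$ be a number field with ring of integers $\cO$, and let $\bfG_g$ be one of $\GL_g$, $\Sp_{2g}$, or $\oO_{g,g}$. In the last case we assume $k=\bfQ$. A subgroup of $\bfG_g(k)$ is \emph{arithmetic} if it is commensurable with $\bfG_g(\cO)$. We write
\[S_g\subset\oH^*(\bfG_g(\cO);\bfQ)\]
for the ring of \emph{stable classes}, those that extend to $\bfG_N(\cO)$ for all $N\ge g$. They are invariant under $\bfG_g(k)$ by Theorem~\ref{thm:invariant} below, so they can be regarded as classes on any arithmetic subgroup. Algebraic groups over $k$ are viewed as groups over $\bfQ$ by restriction of scalars. A module over an arithmetic group is \emph{virtually algebraic} if it agrees on a subgroup of finite index with an algebraic representation of the identity component $\bfG_g^\circ$.

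\begin{bigthm}\label{thm:main}
Let $g\ge1$, let $\Lambda\le\bfG_g(k)$ and $\Gamma\le\bfG_{g+1}(k)$ be arithmetic subgroups with $\Lambda\le\Gamma$, and let $V$ be a finite-dimensional virtually algebraic $\bfQ[\Gamma]$-module. Then, in all degrees,
\[\im\big(\oH^*(\Gamma;V)\longrightarrow\oH^*(\Lambda;V)\big)=S_g\otimes V^\Gamma.\]
In particular, this map is zero if $V^\Gamma=0$.
\end{bigthm}

Taking $V=\bfQ$ and dualising gives the following. It applies for example to $\GL_g(\cO)$, $\SL_g(\bfZ)$, $\Sp_{2g}(\cO)$, $\oO_{g,g}(\bfZ)$, and their congruence subgroups.

\begin{bigcor}\label{cor:homology}
For any sequence $\Gamma_1\le\Gamma_2\le\cdots$ of arithmetic subgroups $\Gamma_g\le\bfG_g(k)$ with union $\Gamma_\infty$, and for all $g\ge1$ and $i\ge0$,
\[\ker\big(\oH_i(\Gamma_g;\bfQ)\to\oH_i(\Gamma_{g+1};\bfQ)\big)=\ker\big(\oH_i(\Gamma_g;\bfQ)\to\oH_i(\Gamma_\infty;\bfQ)\big).\]
\end{bigcor}

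\begin{nrem}
The rings $S_g$ are explicit. For $\GL_g(\bfZ)$, the ring $S_g$ is exterior on Borel's classes of degree $4j+1$ with $1\le j\le(g-3)/2$ \cite{Franke}. For $\Sp_{2g}(\bfZ)$, it is the tautological ring of the moduli space $\mathcal A_g$ of principally polarised abelian varieties, which has dimension $2^{g-1}$ \cite{vdG}. So Theorem~\ref{thm:main} says that \emph{a rational cohomology class on $\mathcal A_g$ is tautological if and only if it is pulled back from $\mathcal A_{g+1}$} along the map that takes the product with a fixed elliptic curve.
\end{nrem}

\subsection*{Invariant classes}
Let $\cH(\bfG_g)$ be the colimit of $\oH^*(\Gamma;\bfQ)$ over all arithmetic subgroups. The group $\bfG_g(k)$ acts on it, and $\oH^*(\Gamma;\bfQ)=\cH(\bfG_g)^\Gamma$ by transfer. The first step towards Theorem~\ref{thm:main} compares two opposite parabolic subgroups of $\bfG_{g+1}$ to show that every restricted class is $\bfG_g(k)$-invariant. The second step identifies the invariant classes.

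\begin{bigthm}\label{thm:invariant}
For a class $\alpha\in\cH(\bfG_g)\otimes\bfR$ of any degree, the following are equivalent.
\begin{enumerate}
\item It lies in $S_g\otimes\bfR$.
\item It is invariant under $\bfG_g(k)$.
\item It is represented by a $\bfG_g(k\otimes\bfR)$-invariant form on the symmetric space.
\end{enumerate}
\end{bigthm}

The closest earlier work is Franke's \cite{Franke}, which uses Eisenstein series to model the classes on which Hecke operators act as they do on constants. This condition is strictly weaker than (ii). For example, all of the two-dimensional space $\oH^6(\mathcal A_3;\bfQ)$ satisfies it, but only a line is stable \cite{Hain,JiPayne}. The complex $\cI$ in Section~\ref{sec:invariant} is Franke's, and complexes of this kind have recently been used in \cite{JiPayne,SpVanishing}. We rederive what we need of his result from a theorem of Zucker \cite{Zucker} and the mean ergodic theorem. The additional point is that the higher cohomology of $\cI$ is spanned by classes that are each supported on one type of boundary component, and that an invariant class pairs trivially with all of these.

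\begin{nrem}
Borel and Yang \cite{BorelYang} identified the cohomology of the rational points of a simply connected simple group with the invariant forms. This does not formally give Theorem~\ref{thm:invariant}, since an invariant class need not a priori extend to the rational points. In a stable range, the triviality of Hecke actions was established by group-theoretic arguments by Calegari and Emerton \cite{CE}.
\end{nrem}

\subsection*{Automorphisms of manifolds}
Now let $\bfG_g$ be $\Sp_{2g}$ or $\oO_{g,g}$ over $\bfQ$ according to the parity of $n$. Let $B_g$ be $\BhAut_\partial(W_{g,1})$ or $\BBlock_\partial(W_{g,1})$, and let $\frh_g$ be the graded Lie algebra that Berglund and Madsen \cite{BM} associate to it (see Section~\ref{sec:manifolds}).

\begin{bigthm}\label{thm:manifolds}
Let $2n\ge6$ and $g\ge1$.
\begin{enumerate}
\item In all degrees, the image of $\oH^*(B_{g+1};\bfQ)\to\oH^*(B_g;\bfQ)$ is isomorphic to
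\[S_g\otimes\im\big(\oH^*_{\CE}(\frh_{g+1})^{\bfG_{g+1}}\longrightarrow\oH^*_{\CE}(\frh_g)^{\bfG_g}\big).\]
\item If $i\le\max\{2n-2,\ n(g+1)/3-1\}$, then every class in $\oH_i(B_g;\bfQ)$ that vanishes in $\oH_i(B_N;\bfQ)$ for some $N$ vanishes in $\oH_i(B_{g+1};\bfQ)$. For homotopy automorphisms, this also holds for $i\le(2n/3)(2-c)(g+1)-1$.
\end{enumerate}
\end{bigthm}

The slope in (ii) grows with the dimension, and in contrast to \cite[Thm B]{Krannich} there is no condition on the Serre filtration of the class. We do not know whether the bound on $i$ can be removed altogether. By (i), that question only involves the Lie algebras $\frh_g$.

\subsection*{Diffeomorphism groups}
The map $\BDiff_\partial(W_{g,1})\to\BBlock_\partial(W_{g,1})$ is a rational homology isomorphism in degrees $*\le2n-5$ for every $g$ (see the discussion preceding \cite[Cor.\,D]{Krannich}). Theorem~\ref{thm:manifolds} therefore has a consequence whose range does not depend on the genus.

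\begin{bigcor}
Let $2n\ge6$, $g\ge1$, and $i\le2n-5$. Every class in $\oH_i(\BDiff_\partial(W_{g,1});\bfQ)$ that vanishes stably vanishes in $\oH_i(\BDiff_\partial(W_{g+1,1});\bfQ)$.
\end{bigcor}

\section{Restriction to a Levi subgroup}\label{sec:levi}
In this section we write $\bfG=\bfG_{g+1}$ and $\bfL=\bfG_g$, with $g\ge1$. Let $U^+$ and $U^-$ be the unipotent radicals of the two opposite parabolic subgroups with Levi factor $\bfL\times\GL_1$. They generate the derived group $\bfG'$ of $\bfG^\circ$ as an algebraic group.

The abstract group $\bfG(k)$ is generated by $U^\pm(k)$ and the complementary block $\bfG_1(k)$, which centralises $\bfL$. Indeed, the groups $U^\pm(k)$ generate $\SL_{g+1}(k)$, $\Sp_{2g+2}(k)$, or the common kernel of determinant and spinor norm, and $\bfG_1(k)$ surjects onto the quotient.

For an algebraic representation $V$ of $\bfG^\circ$, let $\cH(\bfG;V)$ be the colimit of $\oH^*(\Gamma;V)$ over the arithmetic subgroups of $\bfG^\circ(k)$. We use the same notation for subgroups of $\bfG$, and we study the restriction map $r\colon\cH(\bfG;V)\to\cH(\bfL;V)$. The first lemma uses the usual description of the cohomology of a Borel--Serre boundary stratum by Lie algebra cohomology.

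\begin{lem}\label{lem:unipotent}
Let $U$ be $U^+$ or $U^-$. The image of $r$ lies in $\cH(\bfL;V^U)$, and $r(u\alpha)=r(\alpha)$ for all $u\in U(k)$.
\end{lem}

\begin{proof}
The map $r$ factors through $\cH(J;V)$ for $J=\bfL^\circ\ltimes U$. Let $\Omega(U)$ be the algebraic de Rham complex of the affine space $U=J/\bfL^\circ$ over $\bfQ$. Then $\Omega(U)\otimes V$ is a $J$-equivariant resolution of $V$, and its $U$-invariants form the Chevalley--Eilenberg complex $C^*(\fru;V)$. By van Est's theorem \cite{vanEst}, this inclusion induces an isomorphism $\oH^*(\fru;V)\cong\oH^*(\Delta;V)$ for every arithmetic subgroup $\Delta$ of $U$. A comparison of Hochschild--Serre spectral sequences shows that inflation
\[\cH(\bfL;C^*(\fru;V))\longrightarrow\cH(J;\Omega(U)\otimes V)\cong\cH(J;V)\]
is an isomorphism in hypercohomology. It is equivariant for $U(k)$, which acts trivially on the source. This proves the second claim.

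Evaluation at $1\in U$ is an $\bfL^\circ$-equivariant left inverse of $V\to\Omega(U)\otimes V$. Restriction to $\bfL$ is therefore induced by the projection $C^*(\fru;V)\to C^0(\fru;V)=V$. As $\bfL^\circ$ is reductive, $C^*(\fru;V)$ is equivariantly the sum of its cohomology and a contractible complex. So the projection is equivariantly homotopic to a map with values in $\oH^0(\fru;V)=V^U$.
\end{proof}

\begin{prop}\label{prop:levi}\
\begin{enumerate}
\item For $V=\bfQ$, we have $r(\gamma\alpha)=r(\alpha)$ for all $\gamma\in\bfG(k)$. In particular, the image of $r$ consists of $\bfL(k)$-invariant classes.
\item If no nonzero vector of $V$ is fixed by an arithmetic subgroup, then $r=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The equation in (i) holds for $\gamma\in U^\pm(k)$ by Lemma~\ref{lem:unipotent}, and for $\gamma\in\bfG_1(k)$ because this group centralises $\bfL$. These elements generate $\bfG(k)$. The last assertion of (i) follows since $r$ is $\bfL(k)$-equivariant.

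For (ii), write $V=V^{\bfG'}\oplus V'$. The subspaces $(V')^{U^+}$ and $(V')^{U^-}$ intersect trivially, and their sum is a direct summand of $V'$ as an $\bfL^\circ$-representation. So $r$ vanishes on $\cH(\bfG;V')$ by Lemma~\ref{lem:unipotent}. The summand $V^{\bfG'}$ is zero unless $\bfG=\GL_{g+1}$. In that case it becomes a sum of characters after extending scalars, and each of them has infinite image on any arithmetic subgroup $\Gamma$. The scalar matrices in $\Gamma$ and $\Gamma\cap\bfG'(k)$ generate a subgroup of finite index. Hence each character is nontrivial on a central element of $\Gamma$, and $\oH^*(\Gamma;V^{\bfG'})=0$.
\end{proof}

\section{Forms on the Borel--Serre compactification}\label{sec:forms}
From now on $\bfG=\bfG_g$, and $G=\bfG(k\otimes\bfR)$. Let $X=X(\bfG)$ be the quotient of $G$ by a maximal compact subgroup and by the identity component of the real points of the $\bfQ$-split centre of $\bfG^\circ$. Thus $X(\oO_{1,1})$ is a point, and $X(\GL_g)$ has a Euclidean factor of dimension $\operatorname{rank}\cO^\times$. Let $\chi\colon G\to\{\pm1\}$ be the orientation character of $X$. Theorem~\ref{thm:invariant} is trivial for $\oO_{1,1}$, whose arithmetic subgroups are finite, so we assume $\bfG\ne\oO_{1,1}$.

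A \emph{flag} of length $|F|=s\ge0$ is a chain $F=(W_1<\dots<W_s)$ of nonzero proper subspaces of $k^g$ if $\bfG=\GL_g$, and of nonzero isotropic subspaces of $k^{2g}$ otherwise. Each $\bfG(k)$-orbit of flags contains one \emph{standard} flag, whose members are spanned by initial basis vectors. The stabiliser $P_F$ has Levi quotient $\GL_{a_1}\times\dots\times\GL_{a_s}\times\bfG_h$ with $a_1+\dots+a_s+h=g$. It acts on
\[X_F=X(\GL_{a_1})\times\dots\times X(\GL_{a_s})\times X(\bfG_h).\]
The groups $P_F\cap\bfG^\circ$ are the rational parabolic subgroups of $\bfG^\circ$. The nonempty flags fixed by a given proper parabolic subgroup form a contractible simplicial complex. This complex is a simplex, except that in the orthogonal case the edge between two Lagrangians is subdivided by their intersection.

We recall the partial compactification $\overline X$ of Borel and Serre \cite{BorelSerre}. A rational parabolic $P$ has horospherical coordinates $X\cong N_P\times A_P\times X_P$. Here $N_P$ is the real unipotent radical, and $A_P$ has coordinates $t_j=a^{-\alpha_j}$ for $1\le j\le l$, given by the simple roots. The manifold with corners $\overline X$ is covered by the charts $N_P\times[0,\infty)^l\times X_P$. The face $e(P)=\{t=0\}$ is a principal $N_P$-bundle over $X_P$, and its closure is one over $\overline X_P$. If $P=P_F\cap\bfG^\circ$, then $X_P=X_F$. For a neat arithmetic subgroup $\Gamma$, the quotient $\Gamma\backslash\overline X$ is a compact manifold with corners. Collapsing the $N_P$-orbits in each $e(P)$ gives the \emph{reductive Borel--Serre compactification} $\Gamma\backslash\widehat X$.

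Let $\cA_F$ be the complex of smooth real forms on $\overline X_F$ whose pullback to each face $e(P)$ descends to $X_P$. For $F\subset F'$, restriction and descent define a map $\cA_F\to\cA_{F'}$. The alternating sum $\delta$ of these maps and the exterior derivative make $\prod_F\cA_F\otimes\chi$ a double complex with an action of $\bfG(k)$. For an arithmetic subgroup $\Gamma$, we denote by $\cT(\Gamma)$ the total complex with columns
\[\cT^s(\Gamma)=\Big(\prod_{|F|=s}\cA_F\otimes\chi\Big)^\Gamma.\]
We write $\Gamma_F$ for the stabiliser of $F$.

\begin{lem}\label{lem:resolution}\
\begin{enumerate}
\item If $\Gamma$ is neat, then $\cA_F^{\Gamma_F}$ naturally computes $\oH^*(\Gamma_F\backslash\widehat X_F;\bfR)$.
\item The inclusion into $\cT(\Gamma)$ of those forms in $\cT^0(\Gamma)$ that pull back to zero on all boundary faces is a quasi-isomorphism. In particular, $\oH^*(\cT(\Gamma))\cong\oH^*_c(\Gamma\backslash X;\chi)$.
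\end{enumerate}
\end{lem}

\begin{proof}
By passing to a normal subgroup of finite index, we may assume that $\Gamma$ is neat in both parts. A point of $\Gamma\backslash\widehat X$ in the stratum of $P$ has a basis of neighbourhoods with preimages
\[\big((\Gamma\cap N_P)\backslash N_P\big)\times[0,\varepsilon)^l\times D\ \subset\ \Gamma\backslash\overline X,\]
where $D$ is a ball in $X_P$. Bump functions in the last two factors lie in $\cA_\varnothing$, so all the complexes involved are global sections of complexes of fine sheaves. The radial contraction of $[0,\varepsilon)^l\times D$ is $N_P$-equivariant on the chart and preserves each closed face. Its homotopy operator therefore preserves the defining condition of $\cA_\varnothing$. It contracts the local sections onto their restrictions to the central fibre, which are constants. This proves (i) for $F=\varnothing$, and the same argument applies to $X_F$.

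We check (ii) on stalks. There is nothing to prove at an interior point. At a point in the stratum of a proper parabolic $P$, the contraction shows that the forms vanishing on the boundary are acyclic. By the local statement in (i), the stalk of $\cT(\Gamma)$ is quasi-isomorphic to the augmented cochain complex of the complex of flags fixed by $P$. This is acyclic too.
\end{proof}

\begin{lem}\label{lem:extension}
A form $\omega$ on $X$ that is invariant under the identity component of $G$ extends to an element of $\cA_\varnothing$. Its image in $\cA_F$ is its restriction to $X_F=\{1\}\times\{1\}\times X_F\subset X$.
\end{lem}

\begin{proof}
It suffices to work in the chart of a standard parabolic $P$. By invariance under $N_P$ and $A_P$, the form $\omega$ is a sum of terms
\[t_1^{\beta_1}\cdots t_l^{\beta_l}\ \nu\wedge\bigwedge_{j\in J}\frac{dt_j}{t_j}\wedge\omega'.\]
Here $\omega'$ is a form on $X_P$, and $\nu$ is a left-invariant form on $N_P$ dual to root vectors of total weight $\sum\beta_j\alpha_j$. The $\beta_j$ are nonnegative integers. Both claims follow if no term has $\beta_j=0$ for some $j\in J$.

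The terms with $\beta_j=0$ are detected on the orbit of the Levi factor of the $j$th maximal parabolic containing $P$. Let $\mathfrak l$ be the Lie algebra of this Levi factor, $\frn$ that of the unipotent radical, and $\frp$ the $(-1)$-eigenspace of the Cartan involution $\theta$, all modulo the split centre of $\bfG^\circ$. On this orbit, $t_j\partial/\partial t_j$ is the vector field of a generator $Z$ of the split centre of $\mathfrak l$. So we have to show that
\[\omega(Z,Y_1,\dots,Y_q)=0\qquad\text{for }Y_1,\dots,Y_q\in\mathfrak l\cap\frp.\]
Let $(e_b)$ be an orthonormal basis of $\frn$ consisting of eigenvectors of $\ad Z$. Put $\kappa(e)=e+\theta e$ and $\pi(e)=e-\theta e$. The element $\sum_b[\kappa(e_b),\pi(e_b)]=-2\sum_b[e_b,\theta e_b]$ lies in $\mathfrak l\cap\frp$. Under the trace form it is dual to a nonzero multiple of $Y\mapsto\tr(\ad Y|_\frn)$, so it is a nonzero multiple of $Z$. We have $[Y,\kappa(e)]=\pi([Y,e])$ for $Y\in\mathfrak l\cap\frp$. The invariance of $\omega$ under the $\kappa(e_b)$ now gives
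\[\sum_b\omega\big([\kappa(e_b),\pi(e_b)],Y_1,\dots,Y_q\big)=\sum_i\sum_b\omega\big(\pi(e_b),Y_1,\dots,\pi([Y_i,e_b]),\dots,Y_q\big).\]
Each inner sum on the right vanishes, because $\ad Y_i$ is symmetric on $\frn$ and $\omega$ is alternating.
\end{proof}

\section{Invariant classes}\label{sec:invariant}
Let $\Gamma=\bfG(\cO)$ and $\cT=\cT(\Gamma)$. For a flag $F$, let $I_F$ be the space of elements of $\Omega^*(X_F)\otimes\chi$ that are invariant under $P_F(k\otimes\bfR)$. These forms are closed, and they lie in $\cA_F\otimes\chi$ by Lemma~\ref{lem:extension} applied to the factors of $X_F$. Extending them to $\bfG(k)$-invariant families defines a subcomplex
\[\cI\subset\cT,\qquad\cI^s=\bigoplus_{F\text{ standard},\ |F|=s}I_F,\]
whose differential is $\delta$. We write $\oH^s(\cI)$ for its cohomology in column $s$, taking all form degrees together.

\subsection{Averaging}
The analytic input is the following theorem \cite[Thm 1]{Zucker}.

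\begin{thm}[Zucker]\label{thm:zucker}
Let $\Lambda$ be a neat arithmetic subgroup of a semisimple $\bfQ$-group with symmetric space $Y$. For all sufficiently large finite $p$, the $L^p$-cohomology of $\Lambda\backslash Y$ is canonically isomorphic to the cohomology of $\Lambda\backslash\widehat Y$.
\end{thm}

The isomorphism comes from the inclusion of the constant sheaf into the sheaf of $L^p$-forms, so it is natural for coverings and rational translations. One may use either smooth or measurable forms to compute $L^p$-cohomology \cite{GT}, and we use the latter.

\begin{prop}\label{prop:hecke}
There is a convex combination $T$ of elements of $\bfG(k)$ that preserves $\cT$ and satisfies
\[\oH^*(\cT)=\im\big(\oH^*(\cI)\to\oH^*(\cT)\big)+(T-1)\oH^*(\cT).\]
\end{prop}

\begin{proof}
Choose a finite set $\Sigma=\Sigma^{-1}\subset\bfG(k)$ containing $1$ such that
\begin{enumerate}[label=(\alph*)]
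\item every flag lies in $\Gamma\Sigma F$ for some standard $F$, and
\item for each standard $F$, the group generated by $\Sigma\cap P_F(k)$ meets every component of the real Levi quotient, and its closure there contains the identity component of the derived group.
\end{enumerate}
We can arrange (a) since there are finitely many $\Gamma$-orbits of flags. For (b), include generators of the dense subgroup $\SL_2(\cO[1/2])$ of each root $\SL_2(k\otimes\bfR)$, suitable diagonal matrices, and a reflection in the orthogonal case. Write $\Gamma\Sigma\Gamma=\bigsqcup_{i=1}^m\gamma_i\Gamma$ and put $T=\frac1m\sum\gamma_i$. This operator preserves $\cT$ and is the identity on $\cI$.

We claim that for each $s$, the space $\cI^s$ maps isomorphically onto the generalised $1$-eigenspace of $T$ in the cohomology of the column $\cT^s$. Then $T-1$ is invertible on $\oH^*(\cT/\cI)$, and the proposition follows since all these cohomology groups are finite-dimensional.

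For injectivity, suppose that $\omega\in I_F$ equals $d\xi$, where $\xi\in\cA_F$ is invariant under an arithmetic subgroup. The form $*\omega$ is closed and lies in $\cA_F$ by Lemma~\ref{lem:extension}. The form $\xi\wedge*\omega$ vanishes on every face of codimension one, because there it has top degree and descends to a manifold of smaller dimension. By Stokes' theorem $\int\omega\wedge*\omega=0$, so $\omega=0$.

It remains to bound the dimension of the generalised eigenspace by $\dim\cI^s$. Write $X_F=Y_F\times E_F$, where $Y_F$ is the symmetric space of the semisimple part and $E_F$ is Euclidean. After passing to a finite cover, an arithmetic quotient of $X_F$ is the product of an arithmetic quotient of $Y_F$ with a compact torus. Fix a large finite $p>1$. By Lemma~\ref{lem:resolution}, Theorem~\ref{thm:zucker}, and the K\"unneth theorem, $\oH^*(\cT^s)$ is computed, with its action of $T$, by the $\Gamma$-invariant families $(\omega_F)_{|F|=s}$ of $\chi$-twisted forms with the following properties: $\omega_F$ is invariant under the translations of $E_F$, and $\omega_F$ and $d\omega_F$ are $L^p$ on $\Gamma_F\backslash X_F$.

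We take $L^p$-norms with respect to the invariant probability measure, so that they are unchanged by finite covers and by the action of $\bfG(k)$. The closed families form a reflexive Banach space with norm $\max_F\|\omega_F\|_p$, on which $\|T\|\le1$. The map to cohomology is continuous by the open mapping theorem, since the cohomology is finite-dimensional. Thus $T$ is power bounded on cohomology, and its generalised $1$-eigenspace consists of fixed classes. By the mean ergodic theorem, each fixed class is represented by a family $\omega$ with $T\omega=\omega$, that is,
\[\omega_F=\frac1m\sum_i\gamma_i\,\omega_{\gamma_i^{-1}F}\qquad\text{for all }F.\]
The function $F\mapsto\|\omega_F\|_p$ takes finitely many values, and its value at $F$ is at most its average over the $\gamma_i^{-1}F$. By (a) and the maximum principle, it is constant on each $\bfG(k)$-orbit. The strict convexity of $L^p$ then forces $\gamma_i\omega=\omega$ for all $i$. So $\omega$ is invariant under $\Gamma$ and $\Sigma$. By (a), it is determined by its components at standard flags. By (b) and translation invariance, these components lie in the spaces $I_F$. This gives the required bound.
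\end{proof}

\subsection{Classes supported on one type of boundary component}
By Lemma~\ref{lem:resolution} and Poincar\'e duality, there is a perfect pairing
\[\langle-,-\rangle\colon\oH^*(\Gamma';\bfR)\otimes\oH^{\dim X-*}(\cT(\Gamma'))\longrightarrow\bfR\]
for every arithmetic subgroup $\Gamma'$. We normalise it by dividing the integral by the volume of $\Gamma'\backslash X$. It is then compatible with shrinking $\Gamma'$ and invariant under $\bfG(k)$.

\begin{lem}\label{lem:measure}
Let $\alpha\in\cH(\bfG)\otimes\bfR$ be $\bfG(k)$-invariant, and fix $a\ge1$. If $z\in\cI$ is a cocycle supported on flags that have a member of dimension $a$, then $\langle\alpha,z\rangle=0$.
\end{lem}

\begin{proof}
Let $\mathcal W$ be the set of $a$-dimensional subspaces that occur in flags. For a subset $Y\subset\mathcal W$ invariant under an arithmetic subgroup $\Gamma'$, let $z_Y\in\cT(\Gamma')$ consist of the components of $z$ at flags with a member in $Y$. This is a cocycle, since a flag has at most one member of dimension $a$. The function $\mu(Y)=\langle\alpha,z_Y\rangle$ is finitely additive and $\bfG(k)$-invariant. As $\mathcal W$ is a finite union of $\Gamma$-orbits, it suffices to show that $\mu(\Gamma W)=0$ for $W\in\mathcal W$.

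For $\Gamma'\le\Gamma$ of finite index, we have
\begin{equation}\label{eq:measure}
\mu(\Gamma'W)=\frac{[\Gamma_W:\Gamma'_W]}{[\Gamma:\Gamma']}\,\mu(\Gamma W).
\end{equation}
This is seen by decomposing both sets into orbits of a normal subgroup of $\Gamma$ of finite index contained in $\Gamma'$. Let $u\in P_W(k)$ be central in a Levi factor, acting on $W$ by $2$ and trivially on the block $\bfG_{g-a}$. Put $\Gamma'=\Gamma\cap u^{-1}\Gamma u$ and $\Gamma''=u\Gamma'u^{-1}$. Then $\Gamma''W=u\Gamma'W$, so $\mu(\Gamma''W)=\mu(\Gamma'W)$.

The groups $\Gamma'$ and $\Gamma''$ have the same index in $\Gamma$, since conjugation preserves covolumes in a reductive group. The stabilisers $\Gamma'_W$ and $\Gamma''_W$ have the same image in the Levi quotient. Their intersections with the unipotent radical have different covolumes, since $u$ acts on its Lie algebra with determinant of absolute value different from $1$. So the stabilisers have different indices in $\Gamma_W$, and \eqref{eq:measure} gives $\mu(\Gamma W)=0$.
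\end{proof}

\subsection{A bar complex}\label{sec:bar}
We shall show that the cocycles in Lemma~\ref{lem:measure} span $\oH^s(\cI)$ for $s\ge1$. This uses the following classical facts about invariant forms, or equivalently about the cohomology of the compact dual symmetric spaces (see \cite[Sect.\,10]{BorelI} and \cite[Ch.\,III]{MimuraToda}).

\begin{enumerate}[label=(\arabic*)]
\item Represent a point of $X(\GL_a)$ by positive definite matrices $Y_v$, one for each infinite place $v$. Up to powers of $\sqrt{-1}$, the forms
\[x_{v,j}=\tr\big((Y_v^{-1}dY_v)^{2j-1}\big),\qquad1\le j\le a,\quad j\text{ odd if $v$ is real},\]
generate the algebra $E_a$ of invariant forms. It is the exterior algebra on these forms, modulo one linear relation among the $x_{v,1}$ that does not depend on $a$. Under restriction to two blocks, $x_{v,j}$ maps to $x_{v,j}\otimes1+1\otimes x_{v,j}$, where $x_{v,j}=0$ on blocks of size less than $j$.
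\item Suppose that $k$ has a real place, and let $\epsilon=\prod_{v\text{ real}}\operatorname{sgn}\det_v$. The $\epsilon$-twisted invariant forms on $X(\GL_a)$ vanish if $a$ is odd. If $a$ is even, they form a free $E_a$-module on the product $e_a$ of the Euler forms at the real places, and $e_{a+b}$ restricts to $e_a\otimes e_b$ for even $a$ and $b$. If $k$ has no real place, we put $\epsilon=1$.
\item The invariant forms on $X(\Sp_{2h})$ are generated by Chern forms at the real places and trace forms at the complex places. Those on $X(\oO_{h,h})$ are generated by Pontryagin forms. Together with (1), this shows in all cases that every invariant form on $X(\bfG_h)$ is restricted from one on $X(\bfG_{h+1})$.
\end{enumerate}

The character $\chi$ is $\epsilon^{g-1}$ for $\GL_g$, trivial for $\Sp_{2g}$, and $\det^g$ for $\oO_{g,g}$. On a Levi subgroup it restricts to $\epsilon^{g-1}$ on every block in the first case. In the other two cases it is trivial on the general linear blocks. We keep $g$ fixed and use these characters, with the exponents $g-1$ and $g$, to twist forms on blocks of every size.

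For $a\ge1$, let $A_a$ be the dual of the space of twisted invariant forms on $X(\GL_a)$, and put $A_0=\bfR$. Let $M_h$ be the dual of the space of twisted invariant forms on $X(\bfG_h)$, where $h\ge1$ in the general linear case and $h\ge0$ otherwise. Restriction to blocks makes $A=\bigoplus A_a$ an associative algebra and $M=\bigoplus M_h$ a left $A$-module. We grade them by the indices $a$ and $h$, which we call the \emph{weight}, and ignore the degrees of forms. Let $\frm=\bigoplus_{a\ge1}A_a$. By Lemma~\ref{lem:extension}, $\cI^s$ is dual to the weight $g$ part of $\frm^{\otimes s}\otimes M$, and $\delta$ is dual to the bar differential. Hence
\begin{equation}\label{eq:ext}
\oH^s(\cI)\cong\Ext^s_A(M,\bfR)_{\text{weight }g}.
\end{equation}

If the twist on the general linear blocks is trivial, let $w=1$ and let $t\in A_1$ be evaluation at the base point. Otherwise, let $w=2$ and let $t\in A_2$ be the coefficient of $e_2$. We claim that
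\begin{equation}\label{eq:t}
\begin{gathered}
t\text{ is central and not a zero divisor in }A,\qquad\frm^2\subset t\,\frm,\\
\text{and }t\text{ acts on $M$ either injectively or as zero.}
\end{gathered}
\end{equation}
By (1) and (2), the space $A_a$ for $a\ge1$ is nonzero exactly if $w$ divides $a$. It then has a basis dual to the monomials in generators $x_{v,j}$ with $j\le a$. Multiplication by $t$ on either side is the inclusion $A_a\subset A_{a+w}$. A product $A_aA_b$ with $a,b\ge w$ only involves generators with $j\le\max\{a,b\}\le a+b-w$, so it lies in $tA_{a+b-w}$. This proves the first line of \eqref{eq:t}.

For $\GL_g$ we have $M=\frm$, so $t$ is injective on $M$. For $\Sp_{2g}$, and for $\oO_{g,g}$ with $g$ even, $t$ is injective by (3). For $\oO_{g,g}$ with $g$ odd, $t$ acts as zero: a $\det$-twisted invariant form on $X(\oO_{h+1,h+1})$ vanishes on $X(\oO_{h,h})$, because the latter is fixed pointwise by a reflection in the additional hyperbolic plane.

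The proof of the next lemma uses the standard syzygy criterion for generation of $\Ext$-modules (cf.\,\cite{Sjodin}).

\begin{lem}\label{lem:ext}
Let $A$ be a connected weight-graded $\bfR$-algebra and $M$ a nonnegatively graded $A$-module, both of finite type. Suppose that a homogeneous element $t\in\frm$ satisfies \eqref{eq:t}. Then the Yoneda product
\[\Ext^1_A(\bfR,\bfR)\otimes\Ext^{s-1}_A(M,\bfR)\longrightarrow\Ext^s_A(M,\bfR)\]
is surjective in each weight for all $s\ge1$.
\end{lem}

\begin{proof}
Let $0\to R\to P\to M\to0$ be a minimal free cover, so $R\subset\frm P$. For $s=1$, the product is dual to the natural map $R/\frm R\to\frm P/\frm^2P$. So we have to show that $R\cap\frm^2P\subset\frm R$. An element of this intersection has the form $x=ty$, where $y=\sum a_ip_i$ with $a_i\in\frm$ and $p_i\in P$. If $t$ is injective on $M$, then $y\in R$, so $x\in\frm R$. If $tM=0$, then $tp_i\in R$, so $x=\sum a_i(tp_i)\in\frm R$.

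For $s>1$, apply this to the $(s-1)$st minimal syzygy of $M$. It is a submodule of a free module, so $t$ acts injectively on it.
\end{proof}

\subsection{The proofs of Theorems \ref{thm:main} and \ref{thm:invariant}}

\begin{proof}[Proof of Theorem \ref{thm:invariant}]
Proposition~\ref{prop:levi} shows that (i) implies (ii). Fact (3) in Section~\ref{sec:bar} shows that (iii) implies (i).

Suppose that $\alpha$ is $\bfG(k)$-invariant, so in particular $\alpha\in\oH^*(\Gamma;\bfR)$. The space $\oH^0(\cI)$ consists of those $\chi$-twisted invariant forms $\omega$ on $X$ that vanish on the boundary of $\overline X$. For an untwisted invariant form $\eta$, the number $\langle[\eta],\omega\rangle$ is the constant ratio of $\eta\wedge\omega$ to the volume density. The Hodge star shows that this pairing between untwisted and twisted invariant forms is perfect. So we can choose $\eta$ such that the invariant class $\alpha'=\alpha-[\eta]$ pairs trivially with $\oH^0(\cI)$.

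Let $s\ge1$. By \eqref{eq:ext} and Lemma~\ref{lem:ext}, $\oH^s(\cI)$ is spanned by products of a class $\varphi\in\Ext^1_A(\bfR,\bfR)$ of some weight $a$ with the class of a cocycle $z$. In the dual of the bar complex, this product is represented up to sign by $\varphi\otimes z$. This cocycle is supported on flags whose first member has dimension $a$. By Lemma~\ref{lem:measure}, $\alpha'$ pairs trivially with $\oH^s(\cI)$.

Being invariant, $\alpha'$ also pairs trivially with $(T-1)\oH^*(\cT)$. By Proposition~\ref{prop:hecke}, it pairs trivially with all of $\oH^*(\cT)$. Hence $\alpha=[\eta]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We return to the notation of the statement. By transfer, we may compute in the colimits $\cH(\bfG_{g+1};V)$ and $\cH(\bfG_g;V)$. The Zariski closure of an arithmetic subgroup contains the derived group of $\bfG_{g+1}^\circ$, so it is reductive and $V$ is a semisimple $\Gamma$-module. Let $V_0$ be the subspace of vectors with finite orbit, and let $V_1$ be its unique invariant complement. Both are again virtually algebraic. By Proposition~\ref{prop:levi} (ii), restriction vanishes on $\oH^*(\Gamma;V_1)$.

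We have $\oH^*(\Gamma;V_0)=(\cH(\bfG_{g+1})\otimes V_0)^\Gamma$, and restriction is given by $r\otimes\operatorname{id}$. By Proposition~\ref{prop:levi} (i), its image is fixed by $\operatorname{id}\otimes\gamma$ for all $\gamma\in\Gamma$, and it lies in
\[\cH(\bfG_g)^{\bfG_g(k)}\otimes V^\Gamma=S_g\otimes V^\Gamma.\]
The equality is Theorem~\ref{thm:invariant}. Conversely, $S_{g+1}\otimes V^\Gamma$ lies in $\oH^*(\Gamma;V)$, and $S_{g+1}\to S_g$ is surjective by Theorem~\ref{thm:invariant} and fact (3).
\end{proof}

In the situation of Corollary~\ref{cor:homology}, it follows that $\oH^*(\Gamma_N;\bfQ)\to\oH^*(\Gamma_g;\bfQ)$ has image $S_g$ for every $N>g$. The kernels of the dual maps thus do not depend on $N$, which proves the corollary.

\section{Automorphisms of manifolds}\label{sec:manifolds}
Let $H_g=\oH_n(W_{g,1};\bfQ)$, and let $\Gamma_g\le\bfG_g(\bfQ)$ be the image of $\pi_1B_g$. This group is arithmetic, and it is Zariski dense for $g\ge2$. Consider the free graded Lie algebra on $H_g$, placed in degree $n-1$. Let $\frg_g$ be the Lie algebra of its positive degree derivations that annihilate the element dual to the intersection form. For homotopy automorphisms we put $\frh_g=\frg_g$. For block diffeomorphisms we put $\frh_g=\frg_g\oplus\mathfrak a_g$, where $\mathfrak a_g=(H_g\otimes\pi_*(\Omega\mathrm{BO})[-n])_{\ge0}$ is abelian. We use three known results.

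\begin{enumerate}[label=(\alph*)]
\item The space $B_g$ is rationally equivalent to the homotopy orbits of $\Gamma_g$ acting on the realisation of $\frh_g$, compatibly with stabilisation. This is due to Berglund and Stoll \cite[Thm E, Cor.\,G, and their versions for self-equivalences]{BerglundStoll}, who build on work of Berglund and Zeman \cite{BerglundZeman}. Their semisimplicity hypothesis holds because $\bfG_g$ is reductive.
\item The Chevalley--Eilenberg chains $C_q^{\CE}(\frg_g)$ in total degree $q$ are given by a Schur functor of degree at most $3q/n$ in $H_g$, compatibly with stabilisation (\cite{BM}, see \cite[Lem.\,2.1]{Krannich}).
\item For $m\ge2$, the map $\oH_q^{\CE}(\frg_m)_{\bfG_m}\to\oH_q^{\CE}(\frg_{m+1})_{\bfG_{m+1}}$ is an isomorphism if $q\le(2n/3)(2-c)m-1$ \cite[Lem.\,3.1]{Krannich}.
\end{enumerate}

The next lemma shows that the summand $\mathfrak a_g$ imposes no further restriction on the degree.

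\begin{lem}\label{lem:invarianttheory}
Let $N\ge m\ge2$ and $q\le\max\{2n-2,\ nm/3-1\}$. For every Schur functor $P$, of any degree, the map
\[\big(\oH_q^{\CE}(\frg_m)\otimes P(H_m)\big)_{\bfG_m}\longrightarrow\big(\oH_q^{\CE}(\frg_N)\otimes P(H_N)\big)_{\bfG_N}\]
is injective.
\end{lem}

\begin{proof}
Consider the abelian category of $\bfG_m$-equivariant maps $Y\to Y'$ from an algebraic representation of $\bfG_m$ to one of $\bfG_N$. Call an object \emph{good} if
\[(Y\otimes P(H_m))_{\bfG_m}\longrightarrow(Y'\otimes P(H_N))_{\bfG_N}\]
is injective for all $P$. Since taking coinvariants is exact, good objects are closed under subobjects and extensions. By the first fundamental theorem of invariant theory, every invariant functional on a tensor power of $H_m$ is a linear combination of complete contractions, so it extends to $H_N$. Hence the objects $H^{\otimes j}=(H_m^{\otimes j}\to H_N^{\otimes j})$ are good, and so are all Schur functors.

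The generators of $C_*^{\CE}(\frg_m)$ have degree at least $n$, so the differential vanishes on chains of degree less than $2n$. For $q\le2n-2$, the homology therefore agrees with the chains, which are good by (b).

For the other range we use Weyl's theory of traceless tensors \cite[Ch.\,10]{GoodmanWallach}. A partition $\lambda$ with $|\lambda|\le m$ gives an object $V_\lambda=(V_\lambda(H_m)\subset V_\lambda(H_N))$. It is good, being a subobject of $H^{\otimes|\lambda|}$. Both of its terms are absolutely irreducible, and distinct partitions give nonisomorphic representations on both sides. So every nonzero morphism between these objects is an isomorphism. It follows that the class $\mathcal C$ of their finite iterated extensions is closed under kernels and cokernels \cite[Sect.\,1.2]{Ringel}. All objects of $\mathcal C$ are good.

For $j\le m$, filter $H^{\otimes j}$ by the subobjects of tensors that are killed by all $(i+1)$-fold contractions. The $i$-fold contractions embed the $i$th quotient in a sum of copies of the traceless tensors of degree $j-2i$, one for each choice of $i$ disjoint pairs of slots. This embedding is onto. Indeed, let $a_l,b_l$ be a hyperbolic basis. The traceless tensors of degree $j-2i$ are generated under the group action by tensors in $a_1,\dots,a_{j-2i}$. Such a tensor is hit by inserting $a_l\otimes b_l$ into the chosen pairs, using a new index $l$ for each pair. Thus $H^{\otimes j}$ lies in $\mathcal C$, and so does every Schur functor of degree at most $m$.

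If $3(q+1)/n\le m$, then by (b) the chains in degrees at most $q+1$ lie in $\mathcal C$. Hence so does the homology in degree $q$, which is therefore good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifolds}]
By (a), $\oH^*(B_g;\bfQ)$ is the hypercohomology of $\Gamma_g$ with coefficients in $C^*_{\CE}(\frh_g)$, compatibly with stabilisation. A complex of algebraic representations of a reductive group is equivariantly homotopy equivalent to its cohomology, and equivariant chain maps are determined up to equivariant homotopy by their effect on cohomology. We obtain isomorphisms
\[\oH^i(B_g;\bfQ)\cong\bigoplus_{p+q=i}\oH^p\big(\Gamma_g;\oH^q_{\CE}(\frh_g)\big)\]
under which stabilisation is the sum of the compositions
\[\oH^p\big(\Gamma_{g+1};\oH^q_{\CE}(\frh_{g+1})\big)\longrightarrow\oH^p\big(\Gamma_g;\oH^q_{\CE}(\frh_{g+1})\big)\longrightarrow\oH^p\big(\Gamma_g;\oH^q_{\CE}(\frh_g)\big).\]
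By Theorem~\ref{thm:main} and Zariski density, the first map has image $S_g^p\otimes\oH^q_{\CE}(\frh_{g+1})^{\bfG_{g+1}}$. This proves (i).

Now let $i$ be as in (ii), let $q\le i$, and let $N\ge g+1$. The homology of $\frg_g\oplus\mathfrak a_g$ is the tensor product of that of $\frg_g$ with a graded Schur functor in $H_g$. So Lemma~\ref{lem:invarianttheory} with $m=g+1$, or (c) in the additional range for homotopy automorphisms, shows that
\[\oH^q_{\CE}(\frh_N)^{\bfG_N}\longrightarrow\oH^q_{\CE}(\frh_{g+1})^{\bfG_{g+1}}\]
is surjective. The map $S_N\to S_g$ is surjective as well. By the description in (i), the groups $\oH^i(B_N;\bfQ)$ and $\oH^i(B_{g+1};\bfQ)$ thus have the same image in $\oH^i(B_g;\bfQ)$. Dualising gives (ii).
\end{proof}

\end{document}
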